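# Purity and odd vanishing for orbit closures in spherical varieties and their loop spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the intersection cohomology complex of every Borel orbit closure in every complex spherical variety, with coefficients in any equivariant local system, is pointwise pure and has no odd cohomology. We prove the same for Iwahori orbit closures in the loop space of every smooth affine spherical variety. This extends theorems of Lusztig–Vogan, Mars–Springer and Chen–Yi from symmetric to spherical varieties. As a consequence, the Soergel–Lunts formality conjecture holds for all spherical varieties.

## 1. Introduction

We work over $\mathbb C$. Let $G$ be a connected reductive group with Borel subgroup $B$. A normal $G$-variety $X$ is *spherical* if it has an open $B$-orbit. It then has finitely many $B$-orbits. Let $X^\bullet$ be its open $G$-orbit. Put $F=\mathbb C((t))$ and $\mathcal O=\mathbb C[[t]]$, and let $I\subset G(\mathcal O)$ be the Iwahori subgroup attached to $B$.

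We normalize $\mathrm{IC}(O,\mathcal L)$ to restrict to $\mathcal L$ in degree $0$ on $O$. Equivariant local systems have finite monodromy. We take them with rational coefficients and give them Hodge type $(0,0)$. Every complex equivariant local system is a summand of the complexification of a rational one.

### Previous results

Pointwise purity and odd vanishing were known in the following cases.

- Schubert varieties, by Kazhdan–Lusztig [KL].
- $B$-orbit closures in symmetric spaces, by Lusztig–Vogan [LV] and Mars–Springer [MS], and in wonderful group compactifications, by Springer [Sp].
- Iwahori orbit closures in loop spaces of symmetric varieties, by Chen–Yi [CY1], and their twisted forms [CY2].

Brion–Joshua [BJ] proved odd vanishing for closures of $G$-orbits in spherical varieties. Purity is also known for particular non-symmetric loop spaces; see for example [BFGT] and [IG].

The known approach to purity constructs a contracting transversal slice to every orbit. For symmetric spaces the construction uses the involution. Chen and Yi single this out as the obstacle for general spherical varieties. They expect their results to generalize directly "except the pointwise purity and positivity results where the existence of slices is a crucial ingredient" [CY1, §1.2].

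A stabilizer may indeed contain no torus with which to contract. Let $SL_2\times\mathbb G_m\subset Sp_4$ act on isotropic flags in $\mathbb C^2\oplus\mathbb C^2$, and take general vectors $v,w$ in the two summands. The flag $\langle v+w\rangle\subset\langle v,w\rangle$ has a non-open orbit, and its stabilizer has identity component $\mathbb G_a$.

### New results

**Theorem A.** *Let $X$ be any spherical $G$-variety, $O$ a $B$-orbit, and $\mathcal L$ an equivariant local system on $O$. For every $x\in X$, the group $H^i(\mathrm{IC}(O,\mathcal L)_x)$ vanishes for odd $i$ and is pure of Hodge type $(i/2,i/2)$ for even $i$. The same holds for the orbits of any spherical subgroup on $G/B$.*

**Theorem B.** *Let $X$ be a smooth affine spherical $G$-variety. Let $O,O'\subset X^\bullet(F)$ be $I$-orbits, and let $\mathcal L$ be an equivariant local system on $O$. The stalk of $\mathrm{IC}(O,\mathcal L)$ along $O'$ vanishes in odd degrees and is pure of Hodge type $(i/2,i/2)$ in each even degree $i$.*

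The stalks in Theorem B are defined on finite-dimensional transversal models, constructed in §5. The theorem covers all Iwahori orbits for $X=G/H$ with $H$ any reductive spherical subgroup, connected or not. It also covers closures of $G(\mathcal O)$-orbits in $X^\bullet(F)$, since each such orbit has an open $I$-orbit.

By these theorems, the weight polynomial $\sum_{i,w}(-1)^i\dim \mathrm{Gr}^W_wH^i\,q^{w/2}$ of each stalk equals $\sum_i\dim H^{2i}\,q^i$. So these generalized Kazhdan–Lusztig–Vogan polynomials lie in $\mathbb Z_{\ge0}[q]$.

**Corollary C.** *Let $X$ be spherical and let $B\subseteq Q\subseteq G$. Let $\mathcal P$ be the sum of the simple $Q$-equivariant perverse sheaves on $X$, with complex coefficients. Then $D^b_Q(X)$ is equivalent to the category of perfect dg modules over $\mathrm{Ext}^*_Q(\mathcal P,\mathcal P)$ with zero differential.*

For projective $X$, this is the spherical case of the Soergel–Lunts conjecture [Lu, So]. It was known for toric varieties [Lu], smooth complete symmetric varieties [Gu], flag varieties [Sc], and further symmetric varieties and group embeddings [SVW, Jo].

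All our results are in characteristic zero. We do not treat sheaves twisted by characters of $B$ or $I$.

### Method

The argument has parallels with Lusztig and Yun's proof of odd vanishing for $\mathbb Z/m$-graded Lie algebras [LY, §§10–14]. They use a rational cocharacter to reduce an orbit to a graded piece where evenness is known. They compare inductions across the walls of an affine hyperplane arrangement. They then force evenness by self-duality and degree bounds, without any paving. The counterparts of these steps here are Proposition 6.3, Lemma 6.1 and Lemma 3.2.

Lusztig and Yun have a contracting slice at every orbit. Our Lemma 3.2 removes the need for this: a counterexample of minimal codimension can always be pushed up in the weak order. So slices are needed only for a cofinal family of orbits.

The use of $\mathbb P^1$-fibrations follows [LV, MS], and the global models of §5 follow Gaitsgory–Nadler [GN].

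## 2. Hodge-theoretic preliminaries

We use Saito's mixed Hodge modules [Sa]. A complex $\mathcal K$ is

- *Tate at $y$* if all $H^i(\mathcal K_y)$ have only Hodge types $(k,k)$;
- *pure at $y$* if each $H^i(\mathcal K_y)$ is pure of weight $i$;
- *good at $y$* if it is both.

Theorems A and B assert goodness. A *finite* local system is a rational local system with finite monodromy, given type $(0,0)$. Let $\mathcal L$ be finite and put $\mathcal F=\mathrm{IC}(O,\mathcal L)$. We use the following standard facts.

**(H1)** $H^i(\mathcal F_y)$ has weights $\le i$, and $H^0(\mathcal F_y)$ has type $(0,0)$. On a stratum of codimension $c>0$ in $\overline O$, the complex $\mathcal F$ lives in degrees $0\le i<c$. For the claim about $H^0$, pass to the normalization in a cover that trivializes $\mathcal L$.

**(H2)** For proper $\pi$ we have $\pi_*\mathcal F\cong\bigoplus_{Z,j}\mathrm{IC}(Z,\mathcal M_{Z,j})[-j]$, where $\mathcal M_{Z,j}$ is a polarizable variation of Hodge structure of weight $j$. If $\pi$ is projective and $\delta=\dim O-\dim Z$, then $\mathcal M_{Z,j}$ and $\mathcal M_{Z,2\delta-j}$ have the same rank, by relative hard Lefschetz.

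**(H3)** A polarizable variation of type $(k,k)$ with an invariant lattice is a Tate twist of a finite local system, since its monodromy preserves a definite form. All our local systems have invariant lattices. They are subquotients of cohomology sheaves of complexes defined over $\mathbb Z$.

**(H4)** A finite local system on $\mathbb G_m^a\times\mathbb A^b$ is trivialized by a finite cover of the same form, so its $H_c^*$ is Tate. On $\mathbb A^1$ or $\mathbb G_m$, its $H^0_c$ vanishes, its $H^1_c$ has type $(0,0)$, and its $H^2_c$ has type $(1,1)$. Suppose a variety is partitioned into finitely many pieces $\mathbb G_m^a\times\mathbb A^b$, on which $\mathcal K$ has locally constant Tate cohomology. Then $H_c^*(\mathcal K)$ is Tate, by (H3) and dévissage.

A *cone* is an affine scheme of finite type with a $\mathbb G_m$-action contracting it to a point, together with a $\mathbb G_m$-stable stratification. A stratified scheme is *conical at $y$* if, étale locally and compatibly with strata, it is a cone with vertex $y$.

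**Lemma 2.1.** *If a stratified scheme is conical at $y$, then $\mathrm{IC}(O,\mathcal L)$ is pure at $y$ for every stratum $O$ and every finite $\mathcal L$.*

*Proof.* Let $Y$ be the normalization of $\overline O$ in a finite étale cover that trivializes $\mathcal L$. It suffices to treat $\mathrm{IC}_Y$ at a point $\tilde y$ over $y$.

The analytic germ $(Y,\tilde y)$ is determined by a connected finite cover of $O_1\cap\Delta$. Here $O_1$ is a stratum of the cone and $\Delta$ is a small ball about the vertex. The inclusion $O_1\cap\Delta\subset O_1$ is a homotopy equivalence, so the cover extends to an algebraic cover of $O_1$.

Let $Y_1$ be the normalization of $\overline{O_1}$ in that cover. A finite cover of $\mathbb G_m$ acts on $Y_1$ and contracts it to a point $y_1$. The germs $(Y,\tilde y)$ and $(Y_1,y_1)$ are analytically isomorphic, so they have a common étale neighbourhood [Ar, Cor. 2.6].

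As in [KL], the contraction identifies $H^i(\mathrm{IC}_{Y_1,y_1})$ with $IH^i(Y_1)$. The first has weights $\le i$ and the second has weights $\ge i$. ∎

## 3. Two lemmas on $\mathbb P^1$-fibrations

A *chart* of a stack is a smooth morphism to it from a separated scheme of finite type. Stalks, conicality and finiteness of local systems are always understood on charts.

Let $\mathcal Y$ be an algebraic stack locally of finite type, with a locally finite partition into smooth connected locally closed strata. We also allow an increasing union of such stacks, each a closed union of strata in the next. Suppose we are given $\mathbb P^1$-bundles $\pi_s:\mathcal Y\to\mathcal Y_s$, with each $\mathcal Y_s$ similarly partitioned. Assume:

**(a)** On charts, the stratification is étale locally a product along each stratum.

**(b)** For each stratum $Z\subset\mathcal Y_s$, the preimage $\pi_s^{-1}(Z)$ is a union of strata. Étale locally on $Z$, it is the product of $Z$ with a projective line stratified as $\mathbb P^1$, as $\mathbb A^1\sqcup\{\infty\}$, or as $\mathbb G_m\sqcup\{0\}\sqcup\{\infty\}$.

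Then closures of strata are unions of strata. The complexes $\mathrm{IC}(O,\mathcal L)$ and $\pi_{s*}\mathrm{IC}(O,\mathcal L)$ have locally constant cohomology along strata, and hence constant Hodge numbers.

Write $s*O$ for the open stratum of $\pi_s^{-1}\pi_s(O)$. We say that $s$ *raises* $O$ if $s*O\ne O$. In that case $\dim s*O=\dim O+1$. The raising has *type U* if the fibre is $\mathbb A^1\sqcup\{\infty\}$.

Call $O$ a *Tate stratum* if $\mathrm{IC}(O,\mathcal L)$ is Tate everywhere for every finite $\mathcal L$.

**Lemma 3.1.** *If $s$ raises a Tate stratum $O$ with type U, then $s*O$ is a Tate stratum.*

*Proof.* Put $\pi=\pi_s$ and $Z=\pi(O)$. Then $O\to Z$ is an isomorphism and $s*O\to Z$ is an $\mathbb A^1$-bundle. So every finite local system on $s*O$ is the pullback of a finite $\mathcal M$ on $Z$, and its IC complex is $\pi^*\mathrm{IC}(Z,\mathcal M)$.

By (H2), $\mathrm{IC}(Z,\mathcal M)$ is a summand of $\pi_*\mathrm{IC}(O,\pi^*\mathcal M|_O)$. The latter is Tate by (H4). ∎

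A pair of strata $(O,O')$ is *bad* if $\mathrm{IC}(O,\mathcal L)$ fails to be good on $O'$ for some finite $\mathcal L$. It is *minimal* if $\dim O-\dim O'$ is least among all bad pairs in $\mathcal Y$.

**Lemma 3.2.** *If $(O,O')$ is a minimal bad pair and $s$ raises $O'$, then $s$ raises $O$, and $(s*O,s*O')$ is a minimal bad pair.*

*Proof.* Let $\mathcal F=\mathrm{IC}(O,\mathcal L)$ fail to be good on $O'$. Put $d=\dim O$ and $c=d-\dim O'$. Then $c\ge2$ by (H1). By minimality,

$$\mathcal F\text{ is good on every stratum of dimension}>d-c.\tag{1}$$

Put $\pi=\pi_s$ and $Z'=\pi(O')$, so that $\dim Z'=d-c$. Take $z\in Z'$ and write its fibre as $\ell=U\sqcup D$. Here $U\subset s*O'$ is $\mathbb A^1$ or $\mathbb G_m$. The set $D$ consists of one or two points in strata of dimension $d-c$, and it meets $O'$.

*Step 1: $\pi_*\mathcal F$ is not good at $z$.* By (1), (H3) and (H4), the group $H^{i+1}_c(U,\mathcal F)$ is Tate with weights $\ge i$. Consider the exact sequence

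$$H^i(\ell,\mathcal F)\to\bigoplus_{y\in D}H^i(\mathcal F_y)\to H^{i+1}_c(U,\mathcal F).$$

If $\pi_*\mathcal F$ were good at $z$, the middle term would be Tate with weights $\ge i$. Its weights are also $\le i$ by (H1). So $\mathcal F$ would be good on $O'$, a contradiction.

Now decompose $\pi_*\mathcal F$ as in (H2) on a chart through $z$. The local systems $\mathcal M_{Z,j}$ arise by decomposing perverse cohomology by supports. They are therefore canonical, and are defined on whole strata $Z$ of $\mathcal Y_s$. By Step 1, some summand $\mathrm{IC}(Z,\mathcal M_{Z,j})[-j]$ is not good at $z$.

*Step 2: $Z\ne Z'$.* By (H1), $\mathcal F$ lives in degrees $\le c-2$ on $U$ and in degrees $\le c-1$ on $D$. Hence $H^j(\ell,\mathcal F)=0$ for $j>c$. Also $H^c(\ell,\mathcal F)$ is a quotient of $H^2_c(U,\mathcal H^{c-2}\mathcal F)$, which is Tate.

The symmetry $j\leftrightarrow 2c-j$ of (H2) now gives $\mathcal M_{Z',j}=0$ for $j\ne c$. The remaining variation $\mathcal M_{Z',c}$ is Tate and pure of weight $c$. So every summand with $Z=Z'$ is good at $z$.

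*Step 3.* Therefore $\dim Z>d-c$. By (1), $\mathcal F$ is good on $\pi^{-1}(Z)$, so $\pi_*\mathcal F$ is Tate on $Z$ by (H4). Hence $j$ is even, and $\mathcal M=\mathcal M_{Z,j}(j/2)$ is finite by (H3). It follows that $\mathrm{IC}(Z,\mathcal M)$ is not good at $z$.

Let $E$ be the open stratum over $Z$. Pulling back by $\pi$ shows that $(E,s*O')$ is bad. Minimality gives $\dim Z-(d-c)\ge c$, that is, $\dim Z\ge d$.

But $Z\subset\overline{\pi(O)}$. The stratum $\pi(O)$ has dimension $d$ if $s$ raises $O$, and dimension $d-1$ otherwise. So $s$ raises $O$, $Z=\pi(O)$, and $E=s*O$. The new pair again has codimension $c$. ∎

## 4. Spherical varieties

We use the following structure theory [BLV, Br, Ti].

**(S1)** Let $X$ be toroidal. There are a parabolic $P=L\ltimes N\supset B$ and an $L$-stable subvariety $\bar A\subset X$, toric under a quotient torus $A$ of $L$, such that $N\times\bar A\to X$ is an open embedding. Each $G$-orbit meets $\bar A$ in exactly one $A$-orbit.

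Every spherical homogeneous space has a smooth complete toroidal embedding. Every $G$-orbit closure in a spherical variety has a proper equivariant resolution by a smooth toroidal variety.

**(S2)** Let $Y$ be a $G$-orbit in a spherical variety. Its open $B$-orbit has a $B$-stable open neighbourhood $N\times M$. Here $L\ltimes N\supset B$ is a parabolic, and $M$ is an affine spherical $L$-variety whose closed orbit $M_0=M\cap Y$ is fixed pointwise by $[L,L]$.

**(S3)** Write $\mathbb C[M]=\bigoplus_{\chi\in\Gamma}V_\chi$. Consider the cone generated by the weights $\chi+\chi'-\chi''$ with $V_{\chi''}\subset V_\chi V_{\chi'}$. It has linearly independent generators $\sigma_i$, the spherical roots. They are nonnegative combinations of positive roots, and $(\sigma_i,\sigma_j)\le0$ for $i\neq j$ in a Weyl-invariant inner product. Invariant valuations are $\le0$ on each $\sigma_i$.

We prove a stronger form of Theorem A, which is needed for loop spaces.

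**Theorem 4.1.** *Let $X$ be spherical and let $\mathcal S\to[X/G]$ be a smooth morphism of algebraic stacks. Stratify $\mathcal Y=\mathcal S\times_{[X/G]}[X/B]$ by the connected components of the preimages of $B$-orbits. Then $\mathrm{IC}(O,\mathcal L)$ is good everywhere, for every stratum $O$ and every finite $\mathcal L$.*

*Proof.* The minimal parabolics $P_s\supset B$ give bundles $\pi_s$. Property (a) holds for orbit stratifications and their smooth pullbacks. Property (b) holds because a stabilizer in $P_s$ has finitely many orbits on $P_s/B$.

Suppose a bad pair exists. Applying Lemma 3.2 repeatedly, we reach a bad pair $(O,O')$ such that no $s$ raises $O'$. The closure of the corresponding $B$-orbit is stable under every $P_s$. Hence

$$O'\text{ lies over the open }B\text{-orbit of a }G\text{-orbit }Y.\tag{2}$$

*Step 1: the theorem holds for smooth toroidal $X$.* By (2) and (S1), near $O'$ the closure $\overline O$ is smooth and $O$ is the complement of a normal crossing divisor. Locally in the analytic topology, taking roots of coordinates gives a smooth finite cover that trivializes $\mathcal L$. So $\mathrm{IC}(O,\mathcal L)$ is concentrated in degree $0$ near $O'$. It is then good by (H1), a contradiction.

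*Step 2: for any $X$, every stratum is Tate.* Let $\rho:\tilde X\to X_1$ be a smooth toroidal resolution of the closure of the $G$-orbit over which $O$ lies. Pull $\rho$ back to $\mathcal Y$. It is an isomorphism over $O$.

By Step 1, the IC complex $\tilde{\mathcal F}$ of $\mathcal L$ upstairs is good. A fibre $\rho^{-1}(x)$ is a finite union of orbits of the connected solvable group $B_x^\circ$. Each of these lies in a stratum and is isomorphic to some $\mathbb G_m^a\times\mathbb A^b$. By (H4), $\rho_*\tilde{\mathcal F}$ is Tate, and so is its summand $\mathrm{IC}(O,\mathcal L)$.

*Step 3: under (2), $\mathcal Y$ is conical along $O'$.* Use (S2) and (S3). Let $\Gamma_0\subset\Gamma$ be the weights of $\mathbb C[M_0]$. They are characters of $L$. An invariant valuation with centre $M_0$ gives a linear form $v$ that vanishes on $\Gamma_0$ and is positive on $\Gamma\setminus\Gamma_0$.

Identify $\mathbb Q\Gamma$ with its dual by the inner product. Let $v'=v+\sum a_i\sigma_i$ be orthogonal to all $\sigma_i$. The Gram matrix of the $\sigma_i$ is positive definite with nonpositive off-diagonal entries, so its inverse has nonnegative entries. As $(v,\sigma_i)\le0$, all $a_i\ge0$. Elements of $\Gamma$ are dominant, so $v'$ also vanishes on $\Gamma_0$ and is positive on $\Gamma\setminus\Gamma_0$.

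Since $v'$ is orthogonal to the $\sigma_i$, a multiple of it defines an $L$-invariant algebra grading of $\mathbb C[M]$. The resulting $\mathbb G_m$-action contracts $M$ onto $M_0$ and preserves each of the finitely many $(B\cap L)$-orbits. A central subtorus of $L$ maps isogenously onto $M_0$. So $N\times M$ is étale locally the product of a smooth variety with a fibre of $M\to M_0$, and that fibre is a cone.

By Step 2, Step 3 and Lemma 2.1, no pair satisfying (2) is bad. ∎

Theorem A follows by taking $\mathcal S=[X/G]$, and by taking $X=G/H$ with $\mathcal S$ a point.

*Proof of Corollary C.* This is the standard passage from purity to formality; compare [Sc]. Let $\mathcal F$ be the sum of the $\mathrm{IC}(O,\mathcal L)$ over all $Q$-orbits and irreducible rational equivariant local systems. Each $Q$-orbit has an open $B$-orbit, so Theorem A applies to $\mathcal F$. For an orbit inclusion $j$, Theorem A and Verdier duality show that $\mathcal H^bj^*\mathcal F$ and $\mathcal H^bj^!\mathcal F$ are pure and Tate of weight $b$.

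The orbit filtration builds $\mathrm{Ext}^n_Q(\mathcal F,\mathcal F)$ from subquotients of

$$H^a_Q\big(O,\mathcal Hom(\mathcal H^bj^*\mathcal F,\mathcal H^{b'}j^!\mathcal F)\big),\qquad a+b'-b=n.$$

The group $H^a(BQ_x^\circ)$ is pure of weight $a$. So these groups, and hence $\mathrm{Ext}^n$, are pure of weight $n$.

Mixed Hodge modules on stacks have an $\infty$-categorical six-functor formalism compatible with the underlying sheaves [Tu]. Thus $R\mathrm{End}(\mathcal F)$ is an algebra in the derived category of mixed Hodge structures. Over $\mathbb C$, Deligne's splitting of the weight filtration is functorial and compatible with tensor products. We obtain a dg model $\mathcal E=\bigoplus_w\mathcal E_w$ in which $\mathcal E_w$ has cohomology only in degree $w$.

The subalgebra $\bigoplus_w\tau_{\le w}\mathcal E_w$ maps quasi-isomorphically to both $\mathcal E$ and $H^*(\mathcal E)$. The simple perverse sheaves generate $D^b_Q(X)$, and they correspond to shifts of summands of the free $H^*(\mathcal E)$-module. So $R\mathrm{End}(\mathcal P)$ is formal as well, and the corollary follows. ∎

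## 5. Finite-dimensional models of loop spaces

From now on $X$ is smooth, affine and spherical, embedded as a closed subvariety of a representation $V$. "Orbit" means $I$-orbit in $X^\bullet(F)$. For a simple affine reflection $s$, let $P_s\supset I$ be the minimal parahoric.

Apply (S1) to a smooth complete toroidal embedding $\bar X$ of $X^\bullet$. We obtain $P=L\ltimes N$, a maximal torus $T\subset B\cap L$, and a point $x_0$ fixed by $[L,L]$. With $A=Tx_0$, the open $B$-orbit is $X^\circ\cong N\times A$. Each $\nu\in X_*(A)$ gives a loop $x_\nu=\nu(t)\in X^\bullet(\mathbb C[t^{\pm1}])$.

**Lemma 5.1.** *Let $x\in X^\bullet(F)$. There is $m$ such that, for any $\mathbb C$-algebra $R$, every $y\in X(R((t)))$ with $y\equiv x \pmod{t^m}$ equals $gx$ for some $g\in G(R[[t]])$ with $g\equiv1\pmod{t^2}$.*

*Proof.* The map $g\mapsto gx$ is smooth over $F$. By the implicit function theorem, it has a section taking $x$ to $1$, given by power series that converge on a small $t$-adic ball about $x$. Evaluate these series at $y$. ∎

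Let $Q\supset I$ be a parahoric and $\Lambda\subset V(F)$ a $Q$-stable lattice. Let $X_\Lambda$ be the affine scheme of loops in $X$ that lie in $\Lambda$.

Suppose $x\in X^\bullet(F)\cap\Lambda$ and $m$ is large. By Lemma 5.1, $Qx$ is the preimage of the *truncated orbit* of $x$ in $\Lambda/t^m\Lambda$. In particular it is locally closed. Also, the stabilizers of $x$ and of its truncation have the same image in the reductive quotient of $Q$, so this image is closed. Equivariant local systems on $Ix$ are those pulled back from equivariant local systems on truncated orbits.

**Lemma 5.2.** *There are countably many orbits, and each contains a point $gx_\nu$ with $g\in G(\mathbb C)$. For $x\in X^\bullet(F)$, the stabilizer of $x$ in $P_s$ has an open orbit on $P_s/I=\mathbb P^1$ whose complement has at most two points.*

*Proof.* A loop $x$ extends to a point of $\bar X(\mathcal O)$. After translation by $G(\mathbb C)$ it lies in $(N\times\bar A)(\mathcal O)$. So $x\in G(\mathcal O)x_\nu$ with $x_\nu\in\bar A(\mathcal O)$. Note that $G(\mathcal O)=I\cdot G(\mathbb C)$.

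The vector fields from $\mathfrak g$ are tangent to the boundary of $\bar X$. On $N\times\bar A$, the sheaf of such fields is generated by $\mathfrak n+\mathfrak t$. Hence $\mathfrak g(\mathcal O)x_\nu=\mathfrak b(\mathcal O)x_\nu$. So the image in $G$ of the stabilizer of $x_\nu$ in $G(\mathcal O)$ is a spherical subgroup, and $G(\mathcal O)x_\nu$ contains finitely many $I$-orbits. This proves countability.

By countability, the image in $PGL_2$ of a stabilizer in $P_s$ has positive dimension. The last assertion follows. ∎

A complex scheme of finite type that is covered by countably many constructible sets is covered by finitely many of them. So a finite-type family of loops in $X^\bullet(F)$ meets only finitely many orbits.

A *model* at an orbit $O'$ is a pointed scheme $(S,y)$ of finite type with a map $f:S\to X_\Lambda$ such that:

- $f$ sends $\mathbb C$-points into $X^\bullet(F)$, and $x=f(y)$ lies in $O'$;
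- the action map $I\times S\to X_\Lambda$ has the lifting property at $(1,y)$ for surjections of Artinian local $\mathbb C$-algebras.

The map $\kappa:T_yS\to T_xX_\Lambda/(\mathrm{Lie}\,I)x$ is then surjective. The model is *minimal* if $\kappa$ is bijective.

Every model contains a minimal one. To get it, cut $S$ by functions vanishing at $y$ whose differentials form a basis of $(\ker\kappa)^*$. The lifting property survives, since a lift can be corrected by a vector of $\ker\kappa$ together with an element of $\mathrm{Lie}\,I$.

**Lemma 5.3.** *Let $(S,y)$ and $(S',y')$ be models at $O'$ for the same $\Lambda$, with $S'$ minimal. Étale locally at $y$, there is a smooth map $\phi:(S,y)\to(S',y')$ compatible with the preimages of all orbits and with their equivariant local systems. The point $y'$ is isolated in the preimage of $O'$ in $S'$.*

*Proof.* We may assume $f(y)=f'(y')=x$. The lifting property of $S'$ gives $\hat\phi$ and $\hat g$ over $\hat{\mathcal O}_{S,y}$ with $f=\hat g\cdot f'\hat\phi$. By minimality, $d\hat\phi$ is surjective.

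We claim that $\hat\phi$ is formally smooth. Let $a$ be an Artinian point of $S$, and let $b$ lift $\hat\phi(a)$ across a small extension. Then $f(a)$ lifts, so $a$ lifts to some $a'$. The points $\hat\phi(a')$ and $b$ differ by a tangent vector. We remove this difference by correcting $a'$, using the surjectivity of $d\hat\phi$. Thus

$$\hat{\mathcal O}_{S,y}\cong\hat{\mathcal O}_{S',y'}[[u_1,\dots,u_r]].$$

Choose $m$ large enough for each of the finitely many orbits meeting $S$. The congruence $f\equiv g\cdot f'\phi\pmod{t^m\Lambda}$ is a finite system of polynomial equations in $\phi$ and a jet of $g$. By Artin approximation [Ar], it has an étale local solution that agrees with the formal one to first order.

Approximate the $u_i$ as well. Then $(\phi,u):S\to S'\times\mathbb A^r$ induces a surjection between isomorphic complete Noetherian local rings. Such a surjection is an isomorphism, so $(\phi,u)$ is étale at $y$. The congruence and Lemma 5.1 give the stated compatibilities.

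Finally, the reduced preimage of $O'$ in $S'$ maps into the truncated orbit. Its tangent vectors at $y'$ therefore map into $(\mathrm{Lie}\,I)x+(t^m\Lambda\cap T_xX)$. By Lemma 5.1, this space equals $(\mathrm{Lie}\,I)x$. So these vectors vanish, by minimality. ∎

The *stalk of $\mathrm{IC}(O,\mathcal L)$ along $O'$* is defined as the stalk at $y$ of $\mathrm{IC}(f^{-1}O,f^*\mathcal L)$, for any model at $O'$ with $O\subset\Lambda$. By Lemma 5.3 it is independent of the model. It is independent of $\Lambda$, since a model restricts to a model for any smaller stable lattice containing $O'$.

We now construct models and assemble them into one stack. Let $\mathrm{Bun}_Q$ be the smooth algebraic stack of $G$-bundles on $\mathbb P^1$ with $Q$-level structure at $0$. Fix $x_\infty\in X^\bullet(\mathbb C[t^{\pm1}])$.

Let $\mathcal Y_{Q,\Lambda}$ classify pairs $(E,\sigma)$, where $E\in\mathrm{Bun}_Q$ and $\sigma$ is a section of $E\times^GX$ over $\mathbb G_m$. We require $\sigma$ to lie in $\Lambda$ at $0$ and in the $G[[t^{-1}]]$-orbit of $x_\infty$ at $\infty$. By Lemma 5.1, the last condition is a bound on the pole together with a locally closed condition on a jet. So $\mathcal Y_{Q,\Lambda}$ is representable and of finite type over $\mathrm{Bun}_Q$.

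**Lemma 5.4.** *Restriction to the formal disc at $0$ defines a map $\mathcal Y_{Q,\Lambda}\to[X_\Lambda/Q]$ with the lifting property for Artinian local rings.*

*Proof.* Take $(E,\sigma)$ over $R$, a small extension $R'\to R$ with kernel $\mathbb C\epsilon$, and a lift $z$ of the loop at $0$. Trivialize $E$ on both formal discs, so that $\sigma=x_\infty$ at $\infty$.

Lift $E$ with its trivializations. Lift $\sigma$ over $\mathbb G_m$, which is possible because $X$ is smooth and $\mathbb G_m$ is affine. At $0$ and $\infty$, the lift differs from $z$ and from $x_\infty$ by tangent vectors at loops in $X^\bullet$. These vectors come from elements $\xi_0\in\mathfrak g((t))$ and $\xi_\infty\in\mathfrak g((t^{-1}))$. Changing the two gluings of the bundle by $1+\epsilon\xi_0$ and $1+\epsilon\xi_\infty$, with the appropriate signs, removes the differences. ∎

So every chart of $\mathcal Y_{I,\Lambda}$ is locally a model at each of its points. By Lemma 5.2, any given orbit occurs for a suitable $x_\infty$.

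Put $\mathcal Y=\bigcup_\Lambda\mathcal Y_{I,\Lambda}$ and $\mathcal Y_s=\bigcup_\Lambda\mathcal Y_{P_s,\Lambda}$. Stratify them by the connected components of the preimages of $I$-orbits and of $P_s$-orbits.

By Lemma 5.3, the strata of $\mathcal Y$ are smooth and (a) holds. Along a stratum of $\mathcal Y_s$, the truncated loop can étale locally be made constant by $P_s$. Together with Lemma 5.2 this gives (b), and hence also the smoothness of the strata of $\mathcal Y_s$. So §3 applies.

Raising depends only on the underlying orbit, and we also write $s*O$ for orbits. To prove Theorem B, it suffices to show that $\mathcal Y$ has no bad pair.

## 6. Positive orbits and the proof of Theorem B

Consider the apartment $X_*(T)\otimes\mathbb R$, with affine roots $a=\alpha+n$ and root spaces $\mathfrak g_a=t^n\mathfrak g_\alpha$. Call $a$ an *$N$-root* or an *$L$-root* if $\alpha$ is a root of $N$ or of $L$, respectively.

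Let $C_0$ be the alcove of $I$. For an alcove $C=wC_0$ with $w$ in the affine Weyl group, put $I_C=\dot wI\dot w^{-1}$ and

$$[C,x]=I\dot w^{-1}x.$$

This orbit depends only on $C$ and $I_Cx$.

Given $\nu$, choose $p\in X_*(T)\otimes\mathbb Q$ mapping to $-\nu$. For a vector $v$ of weight $\chi$, give $t^nv$ the degree $n+\chi(p)$. This grades $V(F)$ and $\mathfrak g(F)$, in the completed sense, and $x_\nu$ has degree $0$. Let $\mathcal T\subset V(F)$ be the tangent space of $X$ at $x_\nu$. Since $X^\circ=N\times A$, we have

$$\mathcal T=\mathfrak n(F)x_\nu\oplus\mathfrak t(F)x_\nu,\tag{3}$$

compatibly with the gradings, and $\mathfrak n(F)$ injects into $\mathcal T$.

Call $C$ *positive* for $p$ if every $N$-root $a$ with $a(p)\ge0$ is positive on $C$. Then call $[C,x_\nu]$ a *positive orbit*. By (3), positivity implies

$$\mathcal T_{\ge0}\subset(\mathrm{Lie}\,I_C)x_\nu.\tag{4}$$

**Lemma 6.1.** *Let $C$ be positive, and let $C'$ be adjacent to it across a wall $a=0$ of type $s$.*

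1. *If $a$ is an $L$-root, then $[C',x_\nu]=[C,x_\nu]$.*
2. *If $a$ is an $N$-root that is positive on $C'$, then $s$ raises $[C,x_\nu]$ to $[C',x_\nu]$ with type U.*

*In both cases $C'$ is positive.*

*Proof.* Positivity of $C'$ is clear. In case 1, the reflection in the wall has a representative in $[L,L](F)$, and this fixes $x_\nu$.

Consider case 2. The $L$-root spaces kill $x_\nu$. If $b$ is an $N$-root with $\mathfrak g_{-b}\subset\mathrm{Lie}\,I_C$, then $b(p)<0$, so $\mathfrak g_{-b}$ has positive degree. By (3),

$$(\mathrm{Lie}\,I_C)x_\nu=\big((\mathfrak n+\mathfrak t)(F)\cap\mathrm{Lie}\,I_C\big)x_\nu.$$

This space does not contain $\mathfrak g_ax_\nu$. So the orbit of $I_C$ is not open in the orbit of the parahoric of the wall. That is, $s$ raises $[C,x_\nu]$.

Take $0\ne e\in\mathfrak g_{-a}$. It has positive degree. By (3), there is $\eta\in(\mathfrak n+\mathfrak t)(F)$ of the same degree with $(e-\eta)x_\nu=0$. Since $C$ and $C'$ are positive, $\eta$ lies in the pronilpotent radical of the parahoric of the wall.

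Thus $\exp(\mathbb C(e-\eta))$ fixes $x_\nu$ and acts on the projective line of the wall as the root group of $-a$. This group fixes the point $C$ and is transitive on its complement, which contains $C'$. ∎

**Proposition 6.2.** *$\mathcal Y$ is conical along every positive orbit.*

*Proof.* Write the orbit as $Ix$, with $x=\dot w^{-1}x_\nu$, and use the grading defined by $q=w^{-1}p$. Take a large graded $I$-stable lattice $\Lambda$.

Form $\mathcal Y_{I,\Lambda}$ with $x_\infty=x$, and let $S$ be its fibre over the trivial point of $\mathrm{Bun}_I$. The adjoint bundle at that point is a sum of line bundles of degrees $0$ and $-1$, so its $H^1$ vanishes. Hence $S$ is a chart, and $(S,x)$ is a model.

The scheme $S$ consists of the Laurent polynomial loops that lie in $\Lambda$ and in $G[[t^{-1}]]x$. It is locally closed in a finite-dimensional graded vector space $W$.

A multiple of the grading defines a $\mathbb G_m$-action, which combines loop rotation with a cocharacter of $T$. This action fixes $x$ and normalizes $I$ and $G[[t^{-1}]]$. It therefore preserves $S$ and permutes the finitely many orbits that meet $S$. Since $\mathbb C^\times$ is divisible, it preserves each of them.

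Cut $S$ by homogeneous functions to obtain a minimal model $S'$. By (4), $T_xS'$ has only negative degrees. A homogeneous coordinate that vanishes on $x+W_{<0}$ therefore lies in every power of the maximal ideal of $\mathcal O_{S',x}$.

So, near $x$, the scheme $S'$ equals $S'\cap(x+W_{<0})$. This intersection is locally closed, is $\mathbb G_m$-stable and contains $x$. It is therefore closed in $x+W_{<0}$, and is a cone. By Lemma 5.3, every model at $Ix$ for this $\Lambda$ is étale locally the product of this cone with an affine space. ∎

**Proposition 6.3.** *Every stratum of $\mathcal Y$ over a positive orbit is Tate.*

*Proof.* First let $C=wC_0$ be the alcove containing $p+\epsilon\rho^\vee$, where $\rho^\vee$ is regular dominant and $\epsilon>0$ is small. An $N$-root $a$ is positive on $C$ exactly when $a(p)\ge0$. So $C$ is positive.

Put $x=\dot w^{-1}x_\nu$ and $q=w^{-1}p$, and transport the gradings by $\dot w^{-1}$. Since $q\in\overline{C_0}$, there is a parahoric $Q\supset I$ with Lie algebra $\mathfrak g(F)_{\ge0}$. Put $\Lambda=V(F)_{\ge0}$.

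Choose $m$ with $mq$ integral, and put $\tau=t^{1/m}$ and $\zeta=\exp(2\pi iq)\in T$. The element $\zeta$ defines a $\mathbb Z/m$-grading of $\mathfrak g$. Its degree-zero group $G_q=Z_G(\zeta)^\circ$ is the reductive quotient of $Q$. The group $I$ is the preimage of a Borel subgroup $B_q\subset G_q$.

The map $y\mapsto t^qy$ identifies $X_\Lambda$ with the arcs $y'\in X[[\tau]]$ that satisfy $y'(e^{2\pi i/m}\tau)=\zeta y'(\tau)$. Evaluation at $\tau=0$ gives an equivariant map

$$\mathrm{ev}:X_\Lambda\to X^\zeta.$$

It has the infinitesimal lifting property: lift using the smoothness of $X$, then average over $\mathbb Z/m$. By Lemma 5.4, the map $\mathcal Y_{Q,\Lambda}\to[X^\zeta/G_q]$ is therefore smooth. Its base change to $[X^\zeta/B_q]$ is $\mathcal Y_{I,\Lambda}$.

The variety $X^\zeta$ is smooth, and its tangent space at $\mathrm{ev}(x)$ is $\mathcal T_0$. By (4), the orbit $B_q\,\mathrm{ev}(x)$ is open. So the component of $X^\zeta$ that contains it is $G_q$-spherical.

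We claim that $\mathrm{ev}^{-1}(B_q\,\mathrm{ev}(x))=Ix$. Suppose $\mathrm{ev}(y)=\mathrm{ev}(x)$. The lowest term of $y-x$ lies in some $\mathcal T_r$ with $r>0$, so it can be removed by exponentiating an element of $\mathfrak g(F)_r$. Iteration converges in the prounipotent radical of $Q$, which is contained in $I$. This proves the claim.

So the strata over $Ix$ are strata in the sense of Theorem 4.1, and they are Tate.

Now let $C''$ be any positive alcove. A minimal gallery from $C$ to $C''$ crosses only $L$-root walls and $N$-root walls in the positive direction. Lemmas 6.1 and 3.1 carry the Tate property along this gallery. ∎

It remains to show that raising leads to positive orbits. If $N$ is trivial, then $X^\bullet=A$ and every orbit is positive. Theorem B then follows from Propositions 6.2 and 6.3 and Lemma 2.1.

Assume $N\ne1$. Choose $\lambda$ in the coroot lattice that vanishes on the roots of $L$ and is positive on the roots of $N$. Take a minimal gallery $C_0,\dots,C_l=C_0+\lambda$, and continue it by $C_{k+l}=C_k+\lambda$.

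Its sequence of types $s_1,s_2,\dots$ has period $l$. Every wall it crosses is an $N$-root wall, crossed in the positive direction. So every initial segment is a minimal gallery.

**Lemma 6.4.** *For an orbit $O$, put $O_k=s_k*\cdots*s_1*O$. For all large $k$, the orbit $O_k$ is positive and $s_{k+1}$ raises it.*

*Proof.* We first find $x\in O\cap X^\circ(F)$ with $[C_k,x]=O_k$ for all $k$. Start with any $x'\in O$, and label each point $hI$ of the affine flag variety by the orbit $Ih^{-1}x'$.

The minimal galleries of type $(s_1,\dots,s_k)$ from the base point form an iterated $\mathbb A^1$-bundle, on which $I$ acts transitively. At each step, all but finitely many choices give the open label. So the labels are $O_1,\dots,O_k$ on a dense open set of galleries. Hence there is a nonzero regular function on $I$ whose nonvanishing at $g$ implies $[C_k,gx']=O_k$.

There is also a nonzero regular function whose nonvanishing implies $gx'\in X^\circ(F)$, because $I(\mathbb C)$ is Zariski dense in $G_F$. Countably many nonzero regular functions on $I\cong T\times\mathbb A^\infty$ have a common nonvanishing point. Indeed, take coordinates that are algebraically independent over the field generated by their coefficients. This gives $x$.

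Write $x=nax_\nu$, with $n\in N(F)$ and $a\in T(\mathcal O)$. Every root of $N$ tends to $+\infty$ on $C_k$. So for large $k$ we have $n\in I_{C_k}$, and $C_k$ is positive. Then $O_k=[C_k,x_\nu]$, and Lemma 6.1 completes the proof. ∎

*Proof of Theorem B.* Suppose $\mathcal Y$ has a bad pair, and take a minimal one. Run through $s_1,s_2,\dots$. Whenever $s_k$ raises the second member of the pair, raise both members by $s_k$. By Lemma 3.2 this is possible, and the pair stays minimal bad.

By Lemma 6.4, there is a multiple $k_0$ of $l$ such that, from stage $k_0$ on, the second member lies over a positive orbit and is raised at every step. From then on the first member is also raised at every step. Apply Lemma 6.4 to the orbit of the first member at stage $k_0$.

We reach a bad pair $(O,O')$ in which both members lie over positive orbits. For every finite $\mathcal L$, the complex $\mathrm{IC}(O,\mathcal L)$ is Tate by Proposition 6.3. It is pure along $O'$ by Proposition 6.2 and Lemma 2.1. So it is good along $O'$, a contradiction. ∎
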